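\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\calD}{\mathcal D}
\newcommand{\calL}{\mathcal L}
\newcommand{\Maj}{\mathfrak M}
\newcommand{\Min}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}

\title[Primes and rational billiards]
{On the prime number theorem for billiards in rational polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

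\begin{document}

\begin{abstract}
Let $T$ denote the billiard map of a polygon whose angles are rational
multiples of $\pi$. We prove that, for every such polygon and almost every
direction, the averages
\[
 \frac1{\pi(X)}\sum_{p\le X}f(T^px)
\]
converge for every continuous $f$ and every orbit that avoids the vertices.
The limit is the space average, corrected by an explicit congruence
condition. We also prove that the billiard flow equidistributes at prime
times. Both results hold on every translation surface.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected translation surface, and let $\Sigma$ be a
nonempty finite set containing its cone points. A saddle connection is a
straight segment that meets $\Sigma$ exactly in its endpoints. Let $\Gamma$
be a nonempty finite union of saddle connections with disjoint interiors,
which we call edges. Write $\Phi^\theta_t$ for the unit speed flow in
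direction $\theta$, and $T_\theta$ for its first return map to $\Gamma$.
This map preserves the measure on $\Gamma$ given by length transverse to
the flow.

The main example is the unfolding of a rational polygon \cite{ZK,MT}. There
$M$ is glued from finitely many reflected copies of the polygon, $\Sigma$
and $\Gamma$ consist of their vertices and sides, $\Phi^\theta$ is the
billiard flow, and $T_\theta$ sends each collision to the next one.
Kerckhoff, Masur and Smillie \cite{KMS} proved that, on every $M$, the flow
$\Phi^\theta$ is uniquely ergodic for almost every $\theta$. We ask whether
every trajectory remains equidistributed when it is observed only at its
prime-numbered collisions, or only at prime times.

Ergodic averages along the primes converge at almost every point, by
Bourgain \cite{B1} and Wierdl \cite{Wierdl}. Convergence at every point
does not follow from unique ergodicity; see \cite{KLR} for an account of
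this problem. For linear flows on tori, and hence for the flow in an
integrable polygon, it follows from Vinogradov's estimate for exponential
sums over primes. Bourgain \cite{B2} obtained prime number theorems for
certain rank-one systems and exchanges of three intervals, and Ferenczi and
Mauduit \cite{FM} constructed further interval exchanges to which his
method applies. These examples have a special combinatorial structure.
Results about typical surfaces would not settle the question either, since
the unfoldings of polygons form a set of measure zero. Here we treat every
surface.

\begin{theorem}\label{thm:map}
Fix $M$ and $\Gamma$. For almost every $\theta$ there are an integer
$r\ge1$ and a partition of the edges into classes $\Gamma_j$
$(j\in\Z/r\Z)$, with $T_\theta$ mapping $\Gamma_j$ to $\Gamma_{j+1}$, such
that
\[
 \lim_{X\to\infty}\frac1{\pi(X)}\sum_{p\le X}f(T_\theta^px)
 =\frac1{\varphi(r)}\sum_{\substack{a\bmod r\\(a,r)=1}}
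 \int f\,dm_{j+a}
\]
for every $x\in\Gamma_j$ whose forward trajectory avoids $\Sigma$ and every
$f$ that is uniformly continuous on each open edge. Here $m_j$ is the
transverse measure on $\Gamma_j$, normalized to have mass one.
\end{theorem}

\begin{theorem}\label{thm:flow}
Fix $M$, and let $m_M$ be its normalized area. There is a countable set
$\mathcal S\subset(0,\infty)$ with the following property. If $s>0$ and
$s\notin\mathcal S$, then for almost every $\theta$,
\[
 \lim_{X\to\infty}\frac1{\pi(X)}\sum_{p\le X}f(\Phi^\theta_{sp}x)
 =\int_Mf\,dm_M
\]
for every $f\in C(M)$ and every $x$ whose forward trajectory avoids
$\Sigma$. If $\Phi^\theta$ is weakly mixing for almost every $\theta$, then
$\mathcal S$ is empty.
\end{theorem}

\begin{remark}
Count a crossing of an edge positively if it has the same sense as the
flow, and negatively otherwise. Then $r$ is the greatest common divisor of
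the crossing numbers of closed curves in $M\setminus\Sigma$. For a polygon
$r$ is even, because each reflection reverses orientation. The weak mixing
hypothesis holds for the regular $n$-gon with $n\ne3,4,6$ \cite{AD}, and
more generally whenever $M$ has no affine factor map to a circle
\cite{ACF}. Some directions must be excluded in both theorems, since
periodic trajectories always exist. We obtain no rate of convergence.
\end{remark}

We now describe the method. Write $e(t)=\exp(2\pi it)$ and $\T=\R/\Z$. Let
$h(n)$ be the values of a real observable along a trajectory, and put
\[
 S(\alpha)=\sum_{n\le X}\Lambda(n)e(n\alpha),\qquad
 G(\alpha)=\sum_{n\le X}h(n)e(n\alpha).
\]
We must evaluate $\int_\T S\overline G$. On the minor arcs the
Cauchy--Schwarz inequality gives $O(X\sqrt{\log X})$, so it suffices to show
that $|S|^2$ and $|G|^2$ put their mass in different places.

If $\theta$ is very close to the direction of a suitable cylinder of
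periodic trajectories, then at the scale of that cylinder a fixed
proportion of $|G|^2$ looks atomic. On the other hand, Vinogradov's estimate
forces $|S|^2$ to look diffuse at a positive proportion of all scales. For
most $\theta$ these two events occur together at $\gg\log X$ scales, and
each such scale improves the Cauchy--Schwarz inequality by a constant
factor. This saves a power of $X$ without any arithmetic information about
the lengths of the cylinders. The use of approximate periodicity for
interval exchanges goes back to Katok \cite{Katok}. Chaika \cite{Chaika}
proved disjointness results by placing approximate periods in a prescribed
set, and Chaika and Hubert \cite{CH} obtained such periods from cylinders.
We multiply the gains as in Kakutani's theorem on product measures
\cite{Kakutani}.

The same argument with $S$ replaced by $1$ gives
$\|G\|_1\ll X^{1/2-c}$. Bounds for $\|G\|_1$ are also the basis of
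\cite{B2}, where a much larger saving is required. We use ours only on the
major arcs, at the scale $Q^2$, to remove the denominators of size $Q$ by a
large sieve inequality in $L^1$. This leaves finitely many rational
frequencies, for which ergodicity is enough.

Section~\ref{sec:geometry} contains the geometric estimates.
Section~\ref{sec:minor} turns them into a bound for $\int|S||G|$.
Section~\ref{sec:major} treats the major arcs and deduces the two theorems.

\subsection*{AI assistance}
This paper, including its proofs, was written by an AI system.

\section{Cylinders and periodic structures}\label{sec:geometry}

We use flat coordinates $(x_1,x_2)$ and say that the direction of $(u,1)$
has \emph{slope} $u$. The \emph{height} of a segment is its vertical extent,
and a segment is \emph{regular} if it avoids $\Sigma$. After rotating $M$ by
multiples of $\pi/2$, it suffices to consider $|u|\le1$. Standard facts on
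translation surfaces can be found in \cite{MT}.

\begin{lemma}\label{lem:dense}
Suppose that no saddle connection has slope $u_*$, and let $\eps>0$. Then
every sufficiently long regular segment with slope sufficiently close to
$u_*$ is $\eps$-dense in $M$.
\end{lemma}

\begin{proof}
Otherwise there are segments avoiding a fixed ball whose lengths tend to
infinity and whose slopes tend to $u_*$. A limit of these segments meets
$\Sigma$ at most once, so it contains a regular half-trajectory of slope
$u_*$. Every such half-trajectory is dense \cite{ZK}, a contradiction.
\end{proof}

Call a compact interval $J\subset[-1,1]$ with $0<|J|\le1$
\emph{admissible} if no edge has slope in $J$, and every sufficiently long
regular segment with slope in $J$ meets $\Gamma$. By
Lemma~\ref{lem:dense}, countably many admissible intervals cover almost all
of $[-1,1]$. Fix one of them. All constants may depend on $M,\Sigma,\Gamma$
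and $J$.

A \emph{flight} is a piece of trajectory between consecutive crossings of
$\Gamma$. Given $u\in J$, we measure time by one of two clocks.
\begin{enumerate}
\item[(I)] Every flight has duration $1$.
\item[(II)] All edges are horizontal, and a flight of height $y$ has
duration $y\sqrt{1+u^2}$.
\end{enumerate}
A segment of bounded length crosses $\Gamma$ a bounded number of times.
Hence, for either clock, flights have bounded duration, and a string of
consecutive flights of total height $y$ and duration $t$ satisfies
$t+1\asymp y+1$.

Let $b$ be a real function on the set of edges. A regular string of flights,
started at an arbitrary time, defines a step function $g(t)$, equal to the
value of $b$ on the edge crossed last. We say that $g$ is \emph{read} along
the string, and we write $g_v(t)=g(v+t)$.

Let $\lambda_u=|dx_1-u\,dx_2|$ be the transverse measure on $\Gamma$, and
let $\tau(x)$ be the duration of the flight of slope $u$ from $x$. Choose
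$(x,t_0)$ with $0\le t_0<\tau(x)$ according to the normalization of
$\lambda_u\times dt_0$; the normalizing factor is $\asymp1$. Reading along
the trajectory that leaves $x$ at time $-t_0$ gives a stationary random
function $g$. We write $\E_u$ for the expectation, and define the spectral
measure $\sigma_u$ on $\R$ by
$\E_u\,g(t)g(0)=\int e(\alpha t)\,d\sigma_u(\alpha)$.

The Fej\'er and Poisson kernels
\[
 F_W(\alpha)=\frac{\sin^2(\pi W\alpha)}{\pi^2W\alpha^2},\qquad
 P_W(\alpha)=\frac W{\pi(1+W^2\alpha^2)}
\]
have integral one and satisfy
\begin{equation}\label{eq:kernels}
 F_W\ll P_W\asymp\frac1W\int_W^{2W}F_t\,dt,\qquad
 P_W\le\max\Big(\frac WH,\frac HW\Big)P_H.
\end{equation}
We have
\begin{equation}\label{eq:fejer}
 \sigma_u*F_W(\alpha)=\E_u\Psi_{W,\alpha}(g),\qquad\text{where}\quad
 \Psi_{W,\alpha}(g)=\frac1W\left|\int_0^Wg(t)e(-\alpha t)\,dt\right|^2.
\end{equation}

For $H\ge1$, let $M_{u,H}$ be the image of $M$ under the linear map
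\[
 (x_1,x_2)\longmapsto\big(H(x_1-ux_2),\,x_2/H\big).
\]
Let $\sys(u,H)$ be the least length, in the maximum norm, of a saddle
connection on $M_{u,H}$.

\begin{lemma}\label{lem:box}
Let $0<\delta\le1$ and $\sys(u,H)\ge3\delta$. Every regular segment of slope
$u$ and height at most $\delta H$ is a side of a closed parallelogram
embedded in $M\setminus\Sigma$, with horizontal top and bottom of length
$\delta/H$. Any two segments with slopes in $J$ that run through it from
bottom to top cross the same edges in the same order, apart from crossings
within height $O(1)$ of the ends. For clock \textup{(II)}, corresponding
crossings occur at the same height.
\end{lemma}

\begin{proof}
On $M_{u,H}$ the segment is vertical, of length at most $\delta$. Push it to
the left and to the right until it meets $\Sigma$. If this happened within
distance $\delta$ on both sides, there would be a saddle connection of norm
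at most $2\delta$. So one side gives an immersed closed rectangle of width
$\delta$ that avoids $\Sigma$. If two of its points had the same image,
there would be a regular closed geodesic of norm at most $\delta$. The
boundary of its cylinder would then contain a saddle connection of norm at
most $\delta$. Thus the rectangle is embedded.

Return to $M$. No edge ends in the parallelogram, and the edges are
uniformly transverse to the slopes in $J$. Hence, away from the top and
bottom, $\Gamma$ meets the parallelogram in disjoint chords joining its two
long sides. The remaining assertions follow.
\end{proof}

The next lemma compares an arbitrary trajectory with a random one, as in
Boshernitzan's criterion for unique ergodicity \cite{Bosh}.

\begin{lemma}\label{lem:orbit}
There is $c_0\in(0,1)$ such that the following holds. Let $0<\delta\le1$ and
$\sys(u,H)\ge3\delta$, and suppose that $W=c_0\delta H$ is sufficiently
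large. If $g$ is read on $[v_0-W,v_0+3W]$ along a regular trajectory of
slope $u$, then
\[
 \frac1W\int_{v_0}^{v_0+W}\Psi_{W,\alpha}(g_v)\,dv
 \ll\delta^{-2}\,\sigma_u*F_W(\alpha)\qquad(\alpha\in\R).
\]
\end{lemma}

\begin{proof}
For small $c_0$, the flights in question have total height at most
$\delta H$. Apply Lemma~\ref{lem:box} to them. All segments of slope $u$ in
the parallelogram read the same function on $[v_0,v_0+2W]$. Such a segment
and a time $v\in[v_0,v_0+W]$ determine a pair $(x,t_0)$, and distinct
choices give distinct pairs because the parallelogram is embedded. These
pairs have total probability $\asymp W\delta/H\asymp\delta^2$. Restricting
the expectation in \eqref{eq:fejer} to them gives the result.
\end{proof}

We use the following theorem of Minsky and Weiss \cite[Theorem~6.3]{MW}.
There are $\gamma,\varrho_0>0$, depending only on the topology and area of
$(M,\Sigma)$, with the following property. Let $I$ be an interval and
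$0<\varrho\le\varrho_0$. If each saddle connection has norm at least
$\varrho$ on $M_{u,H}$ for some $u\in I$, then
\begin{equation}\label{eq:MW}
 |\{u\in I:\sys(u,H)<\eps\}|\ll(\eps/\varrho)^\gamma|I|\qquad(\eps>0).
\end{equation}
Their theorem applies because $u\mapsto M_{u,H}$ is an affinely parametrized
horocycle.

In the rest of this section, $H,H'$ and $L$ are powers of two, and $J$
carries normalized Lebesgue measure. Let $\calD_H$ be the partition of $J$
into $H^2$ equal intervals. On each of them, $\sys(u,H)$ varies by a factor
of at most $2$. Put $V_H(u)=1+\sys(u_0,H)^{-\gamma/2}$, where $u_0$ is the
left endpoint of the interval containing $u$. The following inequality is of
the type used by Eskin and Masur \cite{EM} and Athreya \cite{Athreya}.

\begin{lemma}\label{lem:drift}
There is $C_1\ge1$ such that, for $H'\ge H$,
\begin{equation}\label{eq:drift}
 \E(V_{H'}\mid\calD_H)\le C_1\big(1+(H/H')^{\gamma/2}V_H\big).
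\end{equation}
In particular, $\E V_H\ll1$ uniformly in $H$.
\end{lemma}

\begin{proof}
Let $I\in\calD_H$ have left endpoint $u_0$. For a saddle connection with
vector $(x_1,x_2)$,
\[
 \max_{u\in\overline I}H'|x_1-ux_2|
 \ge H'\max\Big(|x_1-u_0x_2|,\frac{|I||x_2|}2\Big)
 \ge\frac{|J|}2\,\frac{H'}H\,\sys(u_0,H).
\]
Let $\varrho$ be the minimum of the last expression and $\varrho_0$. By
\eqref{eq:MW}, the mean of $\sys(u,H')^{-\gamma/2}$ over $I$ is
$O(\varrho^{-\gamma/2})$. This proves \eqref{eq:drift}, and the case $H=1$
gives the last assertion.
\end{proof}

We say that a probability measure $\sigma$ on $\R$ is
\emph{$(C,L)$-discrete at scale $H$} if there are $0<\ell\le CH$ and a
probability measure $\nu$ on $\ell^{-1}\Z$ such that
\begin{equation}\label{eq:discrete}
 \sigma*P_H\le C\,\nu*P_H,\qquad \nu*P_{LH}\le C\,\sigma*P_{LH}.
\end{equation}
Until the end of Section~\ref{sec:minor} we assume that $b$ takes the values
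$\pm1$, so that $\sigma_u$ is a probability measure. It is essential in the
next proposition that $C$ does not depend on $L$.

\begin{proposition}\label{prop:scales}
There is $C\ge2$ with the following property. For every sufficiently large
$L$ there are finite unions of intervals $E_H\subset J$ $(H\ge L)$ such
that:
\begin{enumerate}
\item[(i)] if $u\in E_H$, then $\sigma_u$ is $(C,L)$-discrete at scale $H$;
\item[(ii)] if $H_1\ge L$ and $H_{i+1}\ge LH_i$ for $1\le i<k$, then the set
of $u\in J$ lying in fewer than $k/(8L^2)$ of $E_{H_1},\ldots,E_{H_k}$ has
measure $O(\exp(-k/(8L^2)))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $C_2=2C_1$ and $V_*=4C_2^2$. Choose $\delta\in(0,1]$ so that
$V_H(u)\le V_*$ implies $\sys(u_0,H)\ge6\delta$. The surfaces with the same
stratum and area as $M$ and with no saddle connection of norm less than
$6\delta$ form a compact set $\mathcal K$.

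There is $C_3$ such that every surface in $\mathcal K$ has a cylinder of
horizontal width at least $1/C_3$ whose central closed geodesic is
$\delta/20$-dense, has height at most $C_3$, and has slope in $(0,|J|)$.
Indeed, the directions of cylinders on any translation surface are dense,
by Masur's theorem \cite{Masur}. For a single surface we may therefore take
a cylinder whose slope is close to some $u_*\in(0,|J|)$ as in
Lemma~\ref{lem:dense}, with $\eps=\delta/40$. The cylinder persists and
varies continuously on nearby surfaces, and compactness gives a uniform
$C_3$.

Let $I\in\calD_H$ be an interval on which $V_H\le V_*$, and choose such a
cylinder on $M_{u_0,H}$. On $M$ it has slope $u'\in I$ and horizontal width
at least $1/(C_3H)$, and its central geodesic $Z$ has height $\asymp H$.
Select the interval of $\calD_{LH}$ containing $u'$, and let $E_H$ be the
union of the intervals selected in this way.

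To prove (i), let $u$ lie in the selected interval. Then
$|u-u'|\le(LH)^{-2}$ and $\sys(u,H)\ge3\delta$. Reading along $Z$, with the
clock belonging to $u$, gives a function $g^*$ of period $\ell\asymp H$. Let
$\nu$ be the probability measure on $\ell^{-1}\Z$ given by the squared
moduli of its Fourier coefficients. Thus
\[
 \nu*F_W(\alpha)=\frac1\ell\int_0^\ell\Psi_{W,\alpha}(g^*_v)\,dv.
\]

For almost every $x\in\Gamma$, apply Lemma~\ref{lem:box} to the segment of
slope $u$ and height $\delta H$ centred at $x$. On $M_{u,H}$ the
parallelogram is a square of side $\delta$. There $Z$ is $\delta/10$-dense
and has slope at most $L^{-2}$ in absolute value, so it runs through the
square from bottom to top. Consequently there is $x'\in Z\cap\Gamma$, joined
to $x$ by a piece of edge of $\lambda_u$-measure at most $\delta/H$, such
that the trajectory from $x$ and the geodesic $Z$ from $x'$ read the same
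function for a time $\gg H$. The points $x$ attached to a given $x'$ have
measure at most $2\delta/H$. Summing over $x'$ in \eqref{eq:fejer}, we get,
for a small constant $c>0$,
\[
 \sigma_u*F_W(\alpha)\ll\frac1H\int_0^\ell\Psi_{W,\alpha}(g^*_v)\,dv
 \ll\nu*F_W(\alpha)\qquad(0<W\le cH).
\]
By \eqref{eq:kernels}, this gives the first inequality in
\eqref{eq:discrete}.

Conversely, $\Gamma$ meets the open cylinder in disjoint chords, one for
each $x'\in Z\cap\Gamma$. The middle half of each chord has
$\lambda_u$-measure $\gg1/H$. A trajectory of slope $u$ starting there stays
in the cylinder up to height $L^2H/(4C_3)$, and while it does so it reads
the same function as $Z$ does from $x'$. For large $L$ this covers a time at
least $3LH$. Hence
\[
 \sigma_u*F_W(\alpha)\gg\frac1H\int_0^\ell\Psi_{W,\alpha}(g^*_v)\,dv
 \gg\nu*F_W(\alpha)\qquad(0<W\le2LH),
\]
with constants independent of $L$. This gives the second inequality in
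\eqref{eq:discrete}.

To prove (ii), put $H_{k+1}=LH_k$ and $V_i=V_{H_i}$. By \eqref{eq:drift}, we
always have $\E(V_{i+1}\mid\calD_{H_i})\le C_2V_i$. If $V_i>V_*$ and
$L^{\gamma/2}\ge V_*$, the bound improves to $C_2V_i/V_*$. Let $N$ be the
number of $i\le k$ with $V_i>V_*$. Iteration gives $\E V_*^N\ll C_2^k$, so
$N\ge k/2$ has probability $O(2^{-k})$.

When $V_i\le V_*$, the event $E_{H_i}$ has conditional probability $L^{-2}$
given $\calD_{H_i}$, and it is determined by $\calD_{H_{i+1}}$. Therefore
\[
 \E\prod_{\substack{i\le k\\V_i\le V_*}}
 \frac{1-\frac12\mathbf1_{E_{H_i}}}{1-\frac12L^{-2}}=1.
\]
If $N<k/2$ and fewer than $k/(8L^2)$ of the events occur, the product is at
least $\exp(k/(8L^2))$. Markov's inequality completes the proof.
\end{proof}

\section{Poisson integrals and a minor arc bound}\label{sec:minor}

We first show that $\sigma_u$ is usually almost singular with respect to a
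given measure that has little mass on short intervals. Constants may now
depend on $\kappa$.

\begin{proposition}\label{prop:affinity}
For every $0<\kappa<1$ there is $c_1\in(0,1)$ such that the following holds.
Let $H\ge2$, and let $\rho$ be a probability measure on $\R$ with
\begin{equation}\label{eq:frostman}
 \rho(I)\ll H^{-\kappa}\quad(|I|=1/H),\qquad
 \rho(\{|\alpha|>Y\})\ll1/Y\quad(Y\ge1).
\end{equation}
Then, for $u\in J$ outside a set of measure $O(H^{-c_1})$,
\begin{equation}\label{eq:affinity}
 \int_\R\sqrt{(\rho*P_H)(\sigma_u*P_H)}\,d\alpha\ll H^{-c_1}.
\end{equation}
\end{proposition}

We set up the notation and prove two lemmas. With $C$ as in
Proposition~\ref{prop:scales}, put
\[
 \beta=\frac1{2C^2},\qquad m=\Big\lceil\frac{256}{\beta\kappa}\Big\rceil .
\]
Let $K$ be a power of two, sufficiently large in terms of these constants,
and put $L=K^m$ and $H_j=K^j$. Define $n$ by $H_n\le H<H_{n+1}$. We may
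assume that $n$ is large.

By the semigroup property, $P_{H_j}=p_j*P_{H_{j+1}}$, where $p_j$ is a
Poisson kernel with parameter in $[H_j,2H_j]$. For any probability measure
$\omega$ on $\R$, put $\omega_j=\omega*P_{H_j}$. Let $\PP_\omega$ be the law
on paths $(\alpha_0,\ldots,\alpha_n)\in\R^{n+1}$ with density
\begin{equation}\label{eq:path}
 \omega_n(\alpha_n)\prod_{0\le j<n}p_j(\alpha_{j+1}-\alpha_j).
\end{equation}
This is a Markov chain with initial density $\omega_0$ and transition
densities
\[
 p_j(\alpha_{j+1}-\alpha_j)\,
 \frac{\omega_{j+1}(\alpha_{j+1})}{\omega_j(\alpha_j)}.
\]
For a given path, put $z_j=\rho_{j+1}(\alpha_{j+1})/\rho_j(\alpha_j)$. Call
$j$ \emph{active} if $z_j\le K^{1-\kappa/4}$. Call $j\le n-m$ \emph{quiet}
if none of $j,\ldots,j+m-1$ is active, and \emph{diffuse} if
\[
 \PP_\rho(j\text{ is quiet}\mid\alpha_j)\le\beta/8.
\]
The last condition depends only on $j$ and $\alpha_j$.

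\begin{lemma}\label{lem:diffuse}
There is $c>0$ such that, with $\PP_\rho$-probability $1-O(e^{-cn})$, at
least $\kappa n/10$ indices in $[m,n-m]$ are diffuse.
\end{lemma}

\begin{proof}
The first condition in \eqref{eq:frostman} gives
$\rho_n\ll K^{(1-\kappa)n}$. The second gives
\[
 \PP_\rho(\rho_0(\alpha_0)<\eps)\ll\inf_{Y\ge1}(Y\eps+1/Y)\ll\eps^{1/2}
 \qquad(0<\eps<1).
\]
Thus $\prod_jz_j\ll K^{(1-3\kappa/4)n}$, except with exponentially small
probability. Moreover, $1/z_j$ has conditional mean $1$ given
$\alpha_0,\ldots,\alpha_j$, so $\prod_j\max(1,1/z_j)$ has mean at most
$2^n$. Hence $\prod_j\min(1,z_j)\ge4^{-n}$ with probability at least
$1-2^{-n}$. On a path satisfying both bounds, the number $A$ of active
indices obeys
\[
 4^{-n}K^{(1-\kappa/4)(n-A)}\ll K^{(1-3\kappa/4)n}.
\]
If $K^{\kappa/8}\ge4$ and $n$ is large, this implies $A\ge\kappa n/4$.

Let $\mathcal J$ be the set of $j\in[m,n-m]$ for which $j-1$ is active, so
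that $|\mathcal J|\ge A-2m$. Two quiet elements of $\mathcal J$ differ by
more than $m$, so there are at most $n/m$ of them. Let $\mathcal J'$ consist
of the elements of $\mathcal J$ that are not diffuse. Whether
$j\in\mathcal J'$ is determined by $\alpha_{j-1}$ and $\alpha_j$. If it is,
then $j$ is quiet with conditional probability greater than $\beta/8$.
Hence, for each residue $a\bmod m$,
\[
 U_a=\prod_{\substack{j\in\mathcal J'\\j\equiv a\ (\mathrm{mod}\ m)}}
 \frac{1-\frac12\mathbf1_{j\text{ quiet}}}{1-\beta/16}
\]
has mean at most $1$. By H\"older's inequality, so does
$\prod_aU_a^{1/m}$. If $|\mathcal J'|\ge\kappa n/8$, then
\[
 \prod_aU_a^{1/m}\ge
 \exp\Big(\frac1m\Big(\frac{\beta\kappa n}{128}-\frac nm\Big)\Big)
 \ge\exp(n/m^2).
\]
So, with the required probability,
$|\mathcal J\setminus\mathcal J'|\ge\kappa n/8-2m\ge\kappa n/10$.
\end{proof}

\begin{lemma}\label{lem:gain}
Suppose that $\sigma$ is $(C,L)$-discrete at scale $H_j$, and fix a value of
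$\alpha_j$ for which $j$ is diffuse. Let $f_\rho$ and $f_\sigma$ be the
conditional densities of $(\alpha_{j+1},\ldots,\alpha_{j+m})$ under
$\PP_\rho$ and $\PP_\sigma$. Then
\[
 \int_{\R^m}\sqrt{f_\rho f_\sigma}\le1-\beta/8.
\]
\end{lemma}

\begin{proof}
All probabilities in this proof are conditional on $\alpha_j$, and all
implied constants are absolute. Take $\ell$ and $\nu$ from
\eqref{eq:discrete}, put $D=K^{\kappa/8}$, and set
\[
 B_i=\{\alpha\in\R:\dist(\alpha,\ell^{-1}\Z)\le D/H_i\}.
\]
Let $B$ be the event that $\alpha_i\in B_i$ for all $j<i\le j+m$.

Under $\PP_\nu$, the variable $\alpha_i$ has density
$q(\alpha-\alpha_j)\nu_i(\alpha)/\nu_j(\alpha_j)$, where
$q=p_j*\cdots*p_{i-1}$ is a Poisson kernel with parameter in $[H_j,2H_j]$.
For $\xi\in\ell^{-1}\Z$ and $d=|\xi-\alpha_j|$, we claim that
\[
 \int_{|\alpha-\xi|>D/H_i}q(\alpha-\alpha_j)P_{H_i}(\alpha-\xi)\,d\alpha
 \ll\Big(\frac1D+\frac1K\Big)P_{H_j}(d).
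\]
If $d\le1/H_j$ or $|\alpha-\alpha_j|\ge d/2$, then
$q(\alpha-\alpha_j)\ll P_{H_j}(d)$, while the tail of $P_{H_i}$ has mass
$O(1/D)$. In the remaining range $|\alpha-\xi|\ge d/2$, so
$P_{H_i}(\alpha-\xi)\ll P_{H_j}(d)/K$. This proves the claim. Integrating it
against $\nu$ gives $\PP_\nu(\alpha_i\notin B_i)\ll1/D$. Hence
$\PP_\nu(B)\ge1/2$ for large $K$. By \eqref{eq:discrete} we have
$\sigma_j\le C\nu_j$ and $\nu_{j+m}\le C\sigma_{j+m}$, and so
\[
 \PP_\sigma(B)\ge C^{-2}\PP_\nu(B)\ge\beta.
\]

Now let $j\le i<j+m$. Uniformly in $\alpha$,
\[
 \sum_{\xi\in\ell^{-1}\Z}p_i(\alpha+\xi)\ll H_i+\ell\ll CH_i.
\]
Therefore the $\PP_\rho$-probability that $i$ is active and
$\alpha_{i+1}\in B_{i+1}$ is at most
\[
 K^{1-\kappa/4}\sup_{\alpha_i}\int_{B_{i+1}}p_i(\alpha-\alpha_i)\,d\alpha
 \ll K^{1-\kappa/4}\,\frac D{H_{i+1}}\,CH_i=CK^{-\kappa/8}.
\]
On $B$, either one of these $m$ events occurs or $j$ is quiet. Thus, for
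large $K$,
\[
 \PP_\rho(B)\le\beta/8+O(mCK^{-\kappa/8})\le\beta/4.
\]
Finally, by the triangle inequality in $L^2(B)$,
\[
 1-\int\sqrt{f_\rho f_\sigma}
 =\frac12\int\big(\sqrt{f_\sigma}-\sqrt{f_\rho}\big)^2
 \ge\frac12\big(\sqrt\beta-\sqrt{\beta/4}\big)^2=\frac\beta8.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:affinity}]
For $u\in J$, a path, and a residue $a\bmod m$, let $N_a$ be the number of
diffuse $j\in[m,n-m]$ with $j\equiv a\pmod m$ and $u\in E_{H_j}$. A path as
in Lemma~\ref{lem:diffuse} has at least $\kappa n/(10m)$ diffuse indices in
some residue class. Apply Proposition~\ref{prop:scales}(ii) to the
corresponding scales, and then use Fubini's theorem. With
$c_2=\kappa/(80mL^2)$, we find that
\[
 \Theta(u)=\PP_\rho\Big(\max_aN_a<c_2n\Big)
 \qquad\text{satisfies}\qquad
 \int_J\Theta(u)\,du\ll e^{-cn}
\]
for some $c>0$.

Fix $u$ and write $\sigma=\sigma_u$. Let $\mathbb A$ be the measure on paths
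whose density is the geometric mean of those of $\PP_\rho$ and
$\PP_\sigma$. By \eqref{eq:path}, its total mass is
$\int\sqrt{\rho_n\sigma_n}$. For each $a$ we have
\[
 \int(1-\beta/8)^{-N_a}\,d\mathbb A\le1.
\]
To see this, cut the path at the indices congruent to $a$ and integrate out
the blocks, starting with the last. A block counted by $N_a$ is covered by
Lemma~\ref{lem:gain}, and every other block contributes at most $1$ by the
Cauchy--Schwarz inequality. The same inequality shows that the event
$\max_aN_a<c_2n$ has $\mathbb A$-measure at most $\Theta(u)^{1/2}$. Hence
\[
 \int_\R\sqrt{\rho_n\sigma_n}\le m(1-\beta/8)^{c_2n}+\Theta(u)^{1/2}.
\]
Since $P_H\le KP_{H_n}$ and $n\asymp\log H$, the proposition follows from
Markov's inequality.
\end{proof}

We now pass to individual trajectories. Fix $0<\eta\le1$, on which constants
may depend. If $g$ is read on $[n_1,n_2)$ along a regular trajectory of
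slope $u$, where $n_1,n_2\in\Z$, put
\begin{equation}\label{eq:orbitsum}
 h(n)=\frac1\eta\int_n^{n+\eta}g(t)\,dt,\qquad
 G(\alpha)=\sum_{n_1\le n<n_2}h(n)e(n\alpha).
\end{equation}
We call $G$ an \emph{orbit sum} of slope $u$ and length $n_2-n_1$.

\begin{proposition}\label{prop:minor}
There is $c>0$ such that the following holds. Let $H\ge2$, $\Delta>0$ and
$S\in L^2(\T)$. Suppose that $\|S\|_2^2\le\Delta$ and
\begin{equation}\label{eq:localmass}
 \int_I|S|^2\,d\alpha\le H^{-1/20}\Delta
 \qquad\text{for every arc $I$ of length $1/H$}.
\end{equation}
Then, for $u\in J$ outside a set of measure $O(H^{-c})$,
\[
 \int_\T|S(\alpha)||G(\alpha)|\,d\alpha\ll H^{-c}(\Delta X)^{1/2}
\]
for all $X\ge H$ and all orbit sums $G$ of slope $u$ and length at most $X$.
\end{proposition}

\begin{proof}
We may assume that $H$ is large and, at the cost of a factor $2$ in
\eqref{eq:localmass}, that it is a power of two. Let $\rho$ be the
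probability density on $\R$ proportional to
\[
 \frac{1+|S(\alpha)|^2/\Delta}{1+\alpha^2}.
\]
The normalizing factor is $\asymp1$, and \eqref{eq:frostman} holds with
$\kappa=1/20$. Put $\delta=H^{-c_1/8}$ and $W=c_0\delta H$. We discard the
slopes for which \eqref{eq:affinity} fails or $\sys(u,H)<3\delta$. By
Lemma~\ref{lem:drift}, the latter have measure $O(\delta^{\gamma/2})$.

Extend $g$ by zero outside $[n_1,n_2)$, and put
$\psi=\eta^{-1}\mathbf1_{[0,\eta)}$. Choose
$U(\alpha)=\sum_na_ne(-n\alpha)$ with $|U|=|S|$ and $UG=|S||G|$. By
Plancherel's theorem and the bound
$|\widehat\psi(\alpha)|^2\ll(1+\alpha^2)^{-1}$,
\[
 \int_\T|S||G|=\int_\R g(t)\sum_na_n\psi(t-n)\,dt
 \le\int_\R|S||\widehat\psi||\widehat g|
 \ll\Delta^{1/2}\int_\R\sqrt\rho\,|\widehat g|.
\]
We have $|\widehat g|^2*F_W(\alpha)=\int_\R\Psi_{W,\alpha}(g_v)\,dv$. Divide
the range of $v$ into intervals of length $W$. Lemma~\ref{lem:orbit} applies
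to all but $O(1)$ of those that contribute. Also
$\int\Psi_{W,\alpha}(g_v)\,d\alpha\le1$ for every $v$. Therefore
\[
 |\widehat g|^2*F_W\ll\delta^{-2}X\,\sigma_u*F_W+R,
 \qquad R\ge0,\quad\int_\R R\ll W.
\]
Convolve $\sqrt\rho\,|\widehat g|$ with $F_W$ and apply the Cauchy--Schwarz
inequality. Since $F_W\ll\delta^{-1}P_H$, we obtain
\begin{align*}
 \int_\R\sqrt\rho\,|\widehat g|
 &\le\int_\R\sqrt{(\rho*F_W)(|\widehat g|^2*F_W)}\\
 &\ll\delta^{-2}X^{1/2}\int_\R\sqrt{(\rho*P_H)(\sigma_u*P_H)}+W^{1/2}
 \ll H^{-c_1/16}X^{1/2}.\qedhere
\end{align*}
\end{proof}

From now on, $c$ denotes the constant in Proposition~\ref{prop:minor}. Take
$S=\Delta=1$ and $H=X=2^j$, and apply the Borel--Cantelli lemma. For almost
every $u\in J$, all orbit sums of slope $u$ and length at most $X$ then
satisfy
\begin{equation}\label{eq:L1}
 \|G\|_1\ll_uX^{1/2-c}\qquad(X\ge1).
\end{equation}

\section{Major arcs and the proofs of Theorems \ref{thm:map} and
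\ref{thm:flow}}\label{sec:major}

We need two classical results on primes. Put $\calL=\log X$ and
$S(\alpha)=\sum_{n\le X}\Lambda(n)e(n\alpha)$. If $(a,q)=1$ and
$|\alpha-a/q|\le q^{-2}$, then Vinogradov's estimate
\cite[Chapter~25]{Davenport} states that
\begin{equation}\label{eq:vinogradov}
 S(\alpha)\ll\big(Xq^{-1/2}+X^{4/5}+(Xq)^{1/2}\big)\calL^4.
\end{equation}
For fixed $A,B>0$, the Siegel--Walfisz theorem in short intervals (see
\cite{PPS}) states that
\begin{equation}\label{eq:SW}
 \sum_{\substack{y<n\le y+Z\\n\equiv a\ (\mathrm{mod}\ q)}}\Lambda(n)
 =\frac Z{\varphi(q)}+O_{A,B}\Big(\frac Z{(\log y)^A}\Big)
\end{equation}
whenever $(a,q)=1$, $q\le(\log y)^B$ and $y^{2/3}\le Z\le y$.

We also use the large sieve in $L^1$ from \cite[Lemma~2.1]{LSW}. If the
frequencies of a trigonometric polynomial $G$ lie in an interval of length
$N$, and $\mathcal R\subset\T$ is $\delta$-separated, then
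\begin{equation}\label{eq:sampling}
 \sum_{\alpha\in\mathcal R}|G(\alpha)|\ll(N+\delta^{-1})\|G\|_1.
\end{equation}
Indeed, after centring the frequencies, the left side is at most
$\delta^{-1}\|G\|_1+\|G'\|_1$, and Bernstein's inequality applies. As in
\cite[Lemma~2.2]{KLSW}, we apply \eqref{eq:sampling} block by block, so that
a long sum is bounded by an $L^1$ norm at a shorter scale.

\begin{proposition}\label{prop:major}
For almost every $u\in J$ the following holds. Let $b$ be any real function
on the edges for which $\sigma_u$ has no atom at a rational number. Let $g$
be read on $[n_0,\infty)$ along a regular half-trajectory of slope $u$,
where $n_0$ is a positive integer, and define $h$ by \eqref{eq:orbitsum}.
Then
\[
 \sum_{n_0\le n\le X}\Lambda(n)h(n)=o(X).
\]
\end{proposition}

\begin{proof}
Put $h(n)=0$ for $n<n_0$, let $G$ be the orbit sum over $n_0\le n\le X$, and
define
\[
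 \Lambda_Q(n)=\sum_{q\le Q}\frac{\mu(q)}{\varphi(q)}
 \sum_{\substack{a\bmod q\\(a,q)=1}}e(an/q).
\]
We first show that, for almost every $u$, every $b$, every half-trajectory
and every integer $Q_0\ge2$,
\begin{equation}\label{eq:reduction}
 \limsup_{X\to\infty}\frac1X
 \Big|\sum_{n\le X}(\Lambda-\Lambda_{Q_0})(n)h(n)\Big|\ll_{u,b}Q_0^{-c}.
\end{equation}
No hypothesis on $\sigma_u$ is needed here. By linearity, it is enough to
consider the finitely many $b$ with values $\pm1$. By the prime number
theorem, it is enough to let $X$ run through
$X_k=\lfloor\exp\sqrt k\rfloor$, since $X_{k+1}/X_k\to1$.

Put $Y=X^{1/10}$ and $R=\calL^B$, where $B=\max(10,2/c)$. For $q\le Y$ and
$(a,q)=1$, the arcs
\[
 \Maj(q,a)=\Big\{\frac aq+\xi:|\xi|\le\frac Y{qX}\Big\}
\]
are disjoint. Let $\Min$ be the complement of their union. Let $\Maj_0$ be
the union of those with $q\le R$, and for $Q=R,2R,4R,\ldots$ below $Y$, let
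$\Maj_Q$ be the union of those with $Q<q\le2Q$.

Dirichlet's theorem and \eqref{eq:vinogradov} give
$S\ll X^{19/20}\calL^4$ on $\Min$. Hence $S\mathbf1_\Min$ satisfies the
hypotheses of Proposition~\ref{prop:minor} with $H=X$ and
$\Delta=2X\calL$. On $\Maj(q,a)$ we have
\begin{equation}\label{eq:pruning}
 S(a/q+\xi)\ll X\calL^4\big(q+qX|\xi|\big)^{-1/2}.
\end{equation}
For $X|\xi|\le1$ this follows directly from \eqref{eq:vinogradov}. Otherwise
choose a reduced fraction $a'/q'$ with $q'\le2/(q|\xi|)$ and
$|a/q+\xi-a'/q'|\le q|\xi|/(2q')$. It differs from $a/q$, and
$q^2|\xi|\le1$, so $q'\ge1/(2q|\xi|)$. Now apply \eqref{eq:vinogradov} with
$q'$.

By \eqref{eq:pruning}, $\int_{\Maj(q,a)}|S|^2\ll X\calL^9/q$. An arc of
length $Q^{-2}$ meets $O(1)$ of the arcs in $\Maj_Q$, and $Q\ge\calL^{10}$.
So $S\mathbf1_{\Maj_Q}$ satisfies the hypotheses of
Proposition~\ref{prop:minor} with $H=Q^2$ and the same $\Delta$. Summing
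over $Q$ and using $R^{-2c}\le\calL^{-4}$, we get
\begin{equation}\label{eq:outside}
 \int_{\T\setminus\Maj_0}|S||G|\,d\alpha\ll X\calL^{-7/2}
\end{equation}
for all orbit sums of length at most $X$, unless $u$ lies in a set of
measure $O(\calL^{-4})$. For $X=X_k$ this measure is $O(k^{-2})$. Thus, for
almost every $u$, \eqref{eq:outside} holds for all large $k$.

Put $S^\sharp(\alpha)=\sum_{n\le X}\Lambda_R(n)e(n\alpha)$. Summing
geometric series shows that
$\int_{\T\setminus\Maj_0}|S^\sharp|^2\ll R^3X/Y$. For $q\le R$ and
$Z=X/(2Y)$, Gallagher's lemma \cite[Lemma~1]{Gallagher} gives
\[
 \int_{\Maj(q,a)}|S-S^\sharp|^2\,d\alpha
 \ll\frac1{Z^2}\int_\R
 \Big|\sum_{\substack{y<n\le y+Z\\1\le n\le X}}
 (\Lambda-\Lambda_R)(n)e(an/q)\Big|^2dy.
\]
For $Z\le y\le X-Z$, the contributions of $\Lambda$ and $\Lambda_R$ to the
inner sum are both $Z\mu(q)/\varphi(q)+O_A(Z\calL^{-A})$, by \eqref{eq:SW}
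and by summing geometric series, respectively. The other values of $y$
contribute $O(ZR^2)$ to the right side. Taking $A$ large and summing over
the at most $R^2$ arcs, we obtain
$\|S\mathbf1_{\Maj_0}-S^\sharp\|_2^2=o(X)$. Since $\|G\|_2^2\le X$, this and
\eqref{eq:outside} imply
\begin{equation}\label{eq:model}
 \sum_{n\le X}(\Lambda-\Lambda_R)(n)h(n)
 =\int_\T(S-S^\sharp)\overline G\,d\alpha=o(X).
\end{equation}

Next let $Q=2^iQ_0\le R$. Split $G$ into $O(X/Q^2)$ orbit sums of length at
most $Q^2$. The reduced fractions with denominators in $(Q,2Q]$ are
$(2Q)^{-2}$-separated. Applying \eqref{eq:sampling} and \eqref{eq:L1} to
each piece, we get
\[
 \sum_{Q<q\le2Q}\frac1{\varphi(q)}
 \sum_{\substack{a\bmod q\\(a,q)=1}}|G(a/q)|
 \ll_u\frac{\log Q}Q\cdot\frac X{Q^2}\cdot Q^2\cdot Q^{1-2c}
 \ll XQ^{-c}.
\]
Summing over $i$ and using \eqref{eq:model} proves \eqref{eq:reduction}.

It remains to treat the periodic weight $\Lambda_{Q_0}$. By
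Lemma~\ref{lem:drift} and Fatou's lemma, for almost every $u$ there is
$\delta>0$ such that $\sys(u,H)\ge3\delta$ for arbitrarily large $H$. For
these $H$ and $W=c_0\delta H$, the Cauchy--Schwarz inequality and
Lemma~\ref{lem:orbit} give
\[
 \limsup_{X\to\infty}\Big|\frac1X\int_{n_0}^Xg(t)e(-\alpha t)\,dt\Big|^2
 \le\limsup_{X\to\infty}\frac1{XW}\int_{n_0}^X\Psi_{W,\alpha}(g_v)\,dv
 \ll\frac{\sigma_u*F_W(\alpha)}{\delta^2W}.
\]
As $W\to\infty$, the right side tends to $\delta^{-2}\sigma_u(\{\alpha\})$,
which vanishes for rational $\alpha$. Approximation in $L^1$ by
trigonometric polynomials now shows that $\int_{n_0}^Xg(t)w(t)\,dt=o(X)$ for
every bounded measurable $w$ with an integer period. In particular,
$\sum_{n\le X}\Lambda_{Q_0}(n)h(n)=o(X)$. We conclude by letting
$Q_0\to\infty$ in \eqref{eq:reduction}.
\end{proof}

Below we enlarge $\Sigma$ in countably many ways. If $u$ is not the slope of
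a saddle connection for the enlarged set, a trajectory of slope $u$ meets
that set at most once. It is then regular from some time $n_0$ on, which is
all that Proposition~\ref{prop:major} requires. By partial summation, it
suffices to prove both theorems with the weight $\Lambda$.

\begin{proof}[Proof of Theorem~\ref{thm:map}]
Fix an admissible interval $J$, and write $T$ for the return map of slope
$u\in J$. Each edge is crossed in the same sense for all $u\in J$. The
signed crossing numbers of closed curves in $M\setminus\Sigma$ form a group
$r\Z$. Here $r\ge1$, since there are closed geodesics with slope in $J$. Put
an edge in $\Gamma_j$ if the paths from a fixed base point to a point just
beyond that edge have crossing number $j$ modulo $r$. Then $T$ maps
$\Gamma_j$ to $\Gamma_{j+1}$.

Let $r\mid q$. Take $q$ copies of $M$, indexed by $\Z/q\Z$ and cut along
$\Gamma$, and glue them so that each positive crossing raises the index by
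one. This gives a branched cover of $M$ with exactly $r$ components, each of
which is a translation surface. The return map to the lift of $\Gamma$ is
$(x,i)\mapsto(Tx,i+1)$. The component containing a point $(x,i)$ with
$x\in\Gamma_j$ is determined by $i-j$ modulo $r$. By \cite{KMS}, for almost
every $u$ the flow is ergodic on every component of every such cover. If
$F\circ T=\zeta F$ with $\zeta^q=1$, then $F(x)\zeta^{-i}$ is invariant, so
$F$ is almost everywhere constant on each $\Gamma_j$.

Subdivide every edge into $2^k$ equal pieces, adding the new endpoints to
$\Sigma$. Let $f$ be real and constant on each piece. Write $f=f_0+b$, where
$f_0=\int f\,dm_j$ on $\Gamma_j$. By the preceding paragraph, $b$ is
orthogonal to every eigenfunction of $T$ whose eigenvalue is a root of
unity. Hence its spectral measure for clock (I) has no rational atom. With
$\eta=1$ we have $h(n)=b(T^nx)$, so Proposition~\ref{prop:major} gives
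$\sum_{n\le X}\Lambda(n)b(T^nx)=o(X)$. For $x\in\Gamma_j$, the prime number
theorem in progressions modulo $r$ gives
\[
 \frac1X\sum_{n\le X}\Lambda(n)f_0(T^nx)\longrightarrow
 \frac1{\varphi(r)}\sum_{\substack{a\bmod r\\(a,r)=1}}\int f\,dm_{j+a}.
\]
For almost every $u$ this holds for all $k$ at once, and uniform
approximation extends it to every $f$ in the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Call $\alpha\ne0$ exceptional if, for a set of $\theta$ of positive measure,
there is a nonzero $F\in L^2(M)$ with
$F\circ\Phi^\theta_t=e(\alpha t)F$. Let $(f_k)$ be an orthonormal basis of
$L^2(M)$, and let $\sigma_{k,\theta}$ be the spectral measure of $f_k$ under
$\Phi^\theta$. Every exceptional $\alpha$ is an atom of the finite measure
$\sum_k2^{-k}\int\sigma_{k,\theta}\,d\theta$, so there are only countably
many. Let $\mathcal S$ be the set of $s>0$ such that $s\alpha\in\Q$ for some
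exceptional $\alpha$. It is countable, and it is empty under the weak mixing
hypothesis.

Let $s\notin\mathcal S$. After rescaling $M$, we may assume that $s=1$. For
almost every direction the flow is then ergodic, by \cite{KMS}, and has no
eigenfunction with a nonzero rational frequency.

Let $\eps=1/k$. Triangulate $M$ and draw closely spaced horizontal chords in
each triangle. After subdividing the chords and adding their endpoints to
$\Sigma$, we obtain a horizontal $\Gamma$ for which all edges, and all
flights with slope in $[-1,1]$, have length at most $\eps$. Both $[-1,0]$
and $[0,1]$ are admissible. Use clock (II), for which the stationary system
of Section~\ref{sec:geometry} is the flow on $(M,m_M)$, and take
$\eta=\eps$.

Let $f\in C(M)$ be real, with modulus of continuity $\omega_f$. Define $b$
to be the value of $f$ at the midpoint of each edge, and put
$\overline b=\E_u\,g(0)$. Along the trajectory of $x$, for $n\ge n_0$,
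\[
 |h(n)-f(\Phi^\theta_nx)|\le\omega_f(3\eps),\qquad
 \Big|\overline b-\int_Mf\,dm_M\Big|\le\omega_f(3\eps).
\]
The spectral measure belonging to $b-\overline b$ has no rational atom.
Proposition~\ref{prop:major} therefore gives
\[
 \limsup_{X\to\infty}
 \Big|\frac1X\sum_{n\le X}\Lambda(n)f(\Phi^\theta_nx)-\int_Mf\,dm_M\Big|
 \le2\omega_f(3\eps).
\]
The null set of directions excluded here does not depend on $f$ or $x$.
Letting $k\to\infty$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACF} F. Arana-Herrera, J. Chaika and G. Forni,
\emph{Weak mixing in rational billiards}, arXiv:2410.11117.

\bibitem{Athreya} J. S. Athreya, \emph{Quantitative recurrence and large
deviations for Teichm\"uller geodesic flow}, Geom. Dedicata \textbf{119}
(2006), 121--140.

\bibitem{AD} A. Avila and V. Delecroix, \emph{Weak mixing directions in
non-arithmetic Veech surfaces}, J. Amer. Math. Soc. \textbf{29} (2016),
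1167--1208.

\bibitem{Bosh} M. Boshernitzan, \emph{A condition for minimal interval
exchange maps to be uniquely ergodic}, Duke Math. J. \textbf{52} (1985),
723--752.

\bibitem{B1} J. Bourgain, \emph{An approach to pointwise ergodic theorems},
Lecture Notes in Math. \textbf{1317}, Springer, 1988, 204--223.

\bibitem{B2} J. Bourgain, \emph{On the correlation of the Moebius function
with rank-one systems}, J. Anal. Math. \textbf{120} (2013), 105--130.

\bibitem{Chaika} J. Chaika, \emph{Every ergodic transformation is disjoint
from almost every interval exchange transformation}, Ann. of Math. (2)
\textbf{175} (2012), 237--253.

\bibitem{CH} J. Chaika and P. Hubert, \emph{Circle averages and disjointness
in typical translation surfaces on every Teichm\"uller disc}, Bull. Lond.
Math. Soc. \textbf{49} (2017), 755--769.

\bibitem{Davenport} H. Davenport, \emph{Multiplicative Number Theory},
3rd ed., Springer, 2000.

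\bibitem{EM} A. Eskin and H. Masur, \emph{Asymptotic formulas on flat
surfaces}, Ergodic Theory Dynam. Systems \textbf{21} (2001), 443--478.

\bibitem{FM} S. Ferenczi and C. Mauduit, \emph{On Sarnak's conjecture and
Veech's question for interval exchanges}, J. Anal. Math. \textbf{134}
(2018), 545--573.

\bibitem{Gallagher} P. X. Gallagher, \emph{A large sieve density estimate
near $\sigma=1$}, Invent. Math. \textbf{11} (1970), 329--339.

\bibitem{Kakutani} S. Kakutani, \emph{On equivalence of infinite product
measures}, Ann. of Math. (2) \textbf{49} (1948), 214--224.

\bibitem{KLR} A. Kanigowski, M. Lema\'nczyk and M. Radziwi\l\l,
\emph{Prime number theorem for analytic skew products}, Ann. of Math. (2)
\textbf{199} (2024), 591--705.

\bibitem{Katok} A. Katok, \emph{Interval exchange transformations and some
special flows are not mixing}, Israel J. Math. \textbf{35} (1980), 301--310.

\bibitem{KMS} S. Kerckhoff, H. Masur and J. Smillie, \emph{Ergodicity of
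billiard flows and quadratic differentials}, Ann. of Math. (2) \textbf{124}
(1986), 293--311.

\bibitem{KLSW} B. Krause, J. Li, Y.-C. Sun and H. Wang, \emph{On the lower
bound for the $L^1$ norm of Liouville exponential sums. II},
arXiv:2611.10790.

\bibitem{LSW} J. Li, Y.-C. Sun and H. Wang, \emph{On the lower bound for the
$L^1$ norm of Liouville exponential sums. I}, arXiv:2611.03589.

\bibitem{Masur} H. Masur, \emph{Closed trajectories for quadratic
differentials with an application to billiards}, Duke Math. J. \textbf{53}
(1986), 307--314.

\bibitem{MT} H. Masur and S. Tabachnikov, \emph{Rational billiards and flat
structures}, Handbook of Dynamical Systems, Vol.~1A, North-Holland, 2002,
1015--1089.

\bibitem{MW} Y. Minsky and B. Weiss, \emph{Nondivergence of horocyclic flows
on moduli space}, J. Reine Angew. Math. \textbf{552} (2002), 131--177.

\bibitem{PPS} A. Perelli, J. Pintz and S. Salerno, \emph{Bombieri's theorem
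in short intervals}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{11}
(1984), 529--539.

\bibitem{Wierdl} M. Wierdl, \emph{Pointwise ergodic theorem along the prime
numbers}, Israel J. Math. \textbf{64} (1988), 315--336.

\bibitem{ZK} A. N. Zemlyakov and A. B. Katok, \emph{Topological transitivity
of billiards in polygons}, Math. Notes \textbf{18} (1975), 760--764.

\end{thebibliography}

\end{document}
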